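\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\hb}{\mathrm H_{\mathrm b}}
\newcommand{\cb}{\mathrm C_{\mathrm b}}
\newcommand{\ch}{\mathrm C}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}

\title{Amenability and bounded cohomology with trivial coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize amenability by means of bounded cochains with trivial real
coefficients. For each $n\geq4$, a group is amenable if and only if every
bounded real $n$-cocycle has a primitive of no larger norm. Non-amenable groups
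violate this bound by a factor that does not depend on the group, and they do so
relative to any subgroup of infinite index. Without the norm, the conclusion
fails even for limits of hyperbolic groups: we construct a boundedly acyclic
torsion-free Tarski monster with property~(T). Its bounded cohomology relative to
every subgroup vanishes in all positive degrees.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Johnson \cite{Johnson}, a group $\Ga$ is amenable exactly when
$\hb^n(\Ga;V)=0$ for all $n\geq1$ and all dual Banach modules $V$. Monod and Zhou
\cite{MZ} recently showed that any single positive degree suffices. In both
results the module has to vary. On the other hand, the geometric applications
that began with Gromov \cite{Gromov} mostly use the trivial module $\RR$,
together with the norm on cochains. It is therefore natural to ask what trivial
coefficients can detect.

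In negative curvature they detect a great deal. Pagliantini and Rolli \cite{PR}
proved that a finitely generated subgroup $H$ of a free group $\Ga$ of finite
rank at least two has infinite index if and only if $\hb^2(\Ga,H;\RR)\neq0$, and
they computed the exact norm of their classes. Huangfu and Wan \cite{HW} extended
the criterion to Morse subgroups of groups with contracting elements. Every
non-elementary hyperbolic group has infinite dimensional real bounded cohomology
in every degree $n\geq2$, by \cite{MZ} and \cite{FPS}.

\bigskip

For general groups the known results point the other way. A group is
\emph{boundedly acyclic} if $\hb^n(\Ga;\RR)=0$ for all $n\geq1$. Non-amenable
examples were found by Matsumoto and Morita \cite{MM}, and many more are now
known \cite{Loeh,FLM,Monod}. There is even a non-amenable group all of whose
subgroups are boundedly acyclic \cite{CFLM}. Our main result is that trivial
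coefficients characterize amenability nevertheless, once the norm of a primitive
is taken into account.

\begin{thm}\label{thm:main}
For every $n\geq4$ there is $\varepsilon_n>0$ with the following property. Let
$\Ga$ be any infinite group and let $H<\Ga$ be any subgroup of infinite index.
The following are equivalent:
\begin{enumerate}
\item $\Ga$ is amenable.
\item Every cocycle $c\in\cb^n(\Ga)$ has a primitive $b$ with
$\|b\|_\infty\leq\|c\|_\infty$.
\item For every $b\in\cb^{n-1}(\Ga)$ there is $b'\in\cb^{n-1}(\Ga)$ with
\[
\delta b'=\delta b\qquad\text{and}\qquad
\|b'\|_\infty\leq(1+\varepsilon_n)\|\delta b\|_\infty .
\]
\item The conclusion of \textup{(iii)} holds for every relative cochain
$b\in\cb^{n-1}(\Ga,H)$.
\end{enumerate}
\end{thm}

Here $\cb^\ast$ denotes bounded cochains with trivial real coefficients. The best
constant in a bound as in (ii) is the \emph{vanishing modulus} of \cite{FLM,MN}.
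Thus the $n$-th vanishing modulus is at most $1$ for amenable groups and exceeds
$1+\varepsilon_n$ for all other groups. The theorem is false for $n=2$, where
(iii) holds for every group. Our argument does not cover $n=3$.

Our second result shows how little is left when the norm is forgotten. As far as
we know, all earlier non-amenable boundedly acyclic groups contain non-cyclic
abelian subgroups, and most of the proofs rely on commuting conjugates. No such
structure is necessary.

\begin{thm}\label{thm:monster}
There is a torsion-free infinite simple group $T$ such that:
\begin{enumerate}
\item $T$ is boundedly acyclic, and $\mathrm H_n(T;\ZZ)=0$ for all $n\geq1$.
\item Every proper subgroup of $T$ is cyclic.
\item $T$ is a quotient of every non-cyclic torsion-free hyperbolic group. In
particular $T$ is $2$-generated, has property \textup{(T)} and is not amenable.
\end{enumerate}
Given a non-cyclic torsion-free hyperbolic group $\Ga$ and a finite subset
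$M\subset\Ga$, one can choose $T$ and an epimorphism $\Ga\to T$ that is injective
on $M$.
\end{thm}

\begin{cor}\label{cor:relative}
For every subgroup $H<T$ and every $n\geq1$ we have $\hb^n(T,H;\RR)=0$.
\end{cor}

So a free group of finite rank at least two is a limit of groups for which the
criterion of \cite{PR} fails for every proper subgroup and in every degree.
Groups satisfying (ii) and (iii) of Theorem~\ref{thm:monster} are provided by the
work of Ol'shanskii \cite{Olsh}; the new property is (i). It rests on the
following statement, in which the essential point is that the constant does not
depend on the group.

\begin{prop}\label{prop:fill}
For every $n\geq1$ there is a constant $K_n$ such that the following holds. Let
$\Ga$ be a non-trivial torsion-free hyperbolic group and let $z$ be an integral
$n$-cycle in its bar complex. Then $\Ga$ is a malnormal subgroup of a
torsion-free hyperbolic group in which $z$ bounds an integral chain $w$ with
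$|w|_1\leq K_n|z|_1$.
\end{prop}

The construction behind Proposition~\ref{prop:fill} is a variant of relative
strict hyperbolization, which is due to Charney and Davis \cite{CD}, Davis,
Januszkiewicz and Weinberger \cite{DJW} and Belegradek \cite{Bel}. We use it with
a count of simplices.

\medskip

A non-amenable group need not contain any subgroup with non-zero real bounded
cohomology, so Theorem~\ref{thm:main} cannot be proved by extending classes from
subgroups. Instead we map the fundamental group of a closed hyperbolic manifold
\emph{into} $\Ga$, and we choose the vertices of the simplices so generically that
a simplex of bounded size can be recognized from its image. This transplants a
truncated volume cocycle to $\Ga$. Non-amenability provides a bounded primitive
of the volume form on the corresponding covering space, as in the work of Block
and Weinberger \cite{BW}. With it we raise the value of the cochain on a
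fundamental cycle without raising the norm of its coboundary.

We do not know whether a group must be amenable if its vanishing moduli are
bounded independently of the degree.

\subsection{Structure of the paper}
Section~\ref{sec:bc} fixes the notation. Section~\ref{sec:tools} contains the
consequences of non-amenability that we need, and Section~\ref{sec:main} proves
Theorem~\ref{thm:main}. Proposition~\ref{prop:fill} and
Theorem~\ref{thm:monster} are proved in Section~\ref{sec:monster}, which is
independent of the two preceding sections.

\section{Bounded cohomology and primitives}\label{sec:bc}

We use homogeneous cochains. Thus $\cb^n(\Ga)$ is the space of bounded functions
$\Ga^{n+1}\to\RR$ that are invariant under diagonal left translation, with the
supremum norm and the coboundary
\[
\delta b(g_0,\dots,g_{n+1})=\sum_i(-1)^ib(g_0,\dots,\widehat{g_i},\dots,g_{n+1}).
\]
This complex is isometrically isomorphic to the inhomogeneous one used in
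\cite{PR}. For $H<\Ga$, the kernel of the restriction $\cb^n(\Ga)\to\cb^n(H)$ is
denoted by $\cb^n(\Ga,H)$. Its cohomology fits into the exact sequence
\begin{equation}\label{eq:les}
\hb^{n-1}(H;\RR)\longrightarrow\hb^n(\Ga,H;\RR)\longrightarrow\hb^n(\Ga;\RR),
\end{equation}
and $\hb^1(\Ga;\RR)=\hb^1(\Ga,H;\RR)=0$ because bounded homomorphisms to $\RR$
are trivial. The bar complex $\ch_n(\Ga)$ has the $\Ga$-orbits in $\Ga^{n+1}$ as a
basis and carries the $\ell^1$-norm $|\cdot|_1$. Its dual is $\cb^n(\Ga)$.

The next two lemmas are standard; the second goes back to \cite{MM}.

\begin{lemma}\label{lem:amenable}
If $\Ga$ is amenable and $n\geq1$, every cocycle $c\in\cb^n(\Ga)$ has a primitive
$b$ with $\|b\|_\infty\leq\|c\|_\infty$.
\end{lemma}
\begin{proof}
Let $b(g_1,\dots,g_n)$ be the value of a left invariant mean on the function
$g\mapsto c(g,g_1,\dots,g_n)$.
\end{proof}

\begin{lemma}\label{lem:ubc}
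Suppose that for each $n\geq1$ there is $K_n$ such that every integral $n$-cycle
$z$ of $\Ga$ bounds an integral chain of norm at most $K_n|z|_1$. Then $\Ga$ is
boundedly acyclic.
\end{lemma}
\begin{proof}
Let $c\in\cb^{n+1}(\Ga)$ be a cocycle and let $w$ be an integral $(n+1)$-chain.
Choose $w'$ with $\partial w'=\partial w$ and $|w'|_1\leq K_n|\partial w|_1$. The
cycle $w-w'$ is a boundary, so
\[
|c(w)|=|c(w')|\leq K_n\|c\|_\infty|\partial w|_1 .
\]
By scaling and continuity the outer inequality holds for all real chains $w$.
Hence $\partial w\mapsto c(w)$ is a well-defined bounded functional on the
boundaries. A Hahn--Banach extension is a bounded primitive of $c$.
\end{proof}

\section{Non-amenable groups and the volume cocycle}\label{sec:tools}

Throughout this section $\Ga$ is a non-amenable group and $H<\Ga$ is a subgroup
of infinite index.

\subsection{Uniform expansion}
The first lemma makes the gap in Theorem~\ref{thm:main} independent of the group.
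Its proof follows the zig-zag argument of \cite{RVW}. Let $a_1,\dots,a_7$ be a
basis of the free group $\FF_7$.

\begin{lemma}\label{lem:expansion}
There is an absolute constant $h>0$ for which one can find a finite index
subgroup $F<\FF_7$ and a homomorphism $\rho_0:F\to\Ga$ such that
\[
\sum_{i=1}^7\sum_{p\in\Omega}|\xi(p)-\xi(pa_i)|\geq h\sum_{p\in\Omega}|\xi(p)|
\]
for every finitely supported function $\xi$ on
$\Omega=\ker\rho_0\backslash\FF_7$.
\end{lemma}
\begin{proof}
By Kesten's criterion, a convolution power of a suitable finitely supported
probability measure on $\Ga$ has norm at most $1/4$ in the right regular
representation. Approximating this measure in $\ell^1$, we find for every
sufficiently large finite set $V$ a family $(s_v)_{v\in V}$ in $\Ga$ such that
the average of the right translations by the $s_v$ has norm at most $1/2$.

Take $V=\mathrm{SL}_3(\ZZ/q)$ with $q$ a large prime, and let $a_1,\dots,a_6$ act
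on $V$ by right multiplication with the elementary matrices. Let $\FF_7$ act on
the right on $\Ga\times V$ by
\[
(g,v)a_i=(g,va_i)\quad(i\leq6),\qquad (g,v)a_7=(gs_v,v).
\]
Write $U_i$ for the unitary of $\ell^2(\Ga\times V)$ induced by $a_i$, and $P$ for
the projection that averages over $V$. Then $\|PU_7P\|\leq1/2$. Put
$D(\xi)^2=\sum_i\|\xi-U_i\xi\|_2^2$. Property (T) of $\mathrm{SL}_3(\ZZ)$ gives
$\|\xi-P\xi\|_2\leq\kappa D(\xi)$ for an absolute constant $\kappa$. From
\[
\xi=(\xi-P\xi)+PU_7P\xi+PU_7(\xi-P\xi)+P(\xi-U_7\xi)
\]
we obtain $\|\xi\|_2\leq(4\kappa+2)D(\xi)$. Applying this to $\sqrt{|\xi|}$ gives
the required $\ell^1$ inequality on $\Ga\times V$, with $h=(4\kappa+2)^{-2}$.

Fix $v_0\in V$ and let $F$ be the stabilizer of $\Ga\times\{v_0\}$. Define
$\rho_0$ by $(1,v_0)u=(\rho_0(u),v_0)$. It is a homomorphism, since the action
commutes with left translation by $\Ga$. The orbit of $(1,v_0)$ is $\Omega$.
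\end{proof}

\subsection{Primitives of the volume cocycle}
Fix $m\geq3$. For $x_0,\dots,x_m\in\HH^m$ let $\vol(x_0,\dots,x_m)$ be the signed
volume of their convex hull, divided by the supremum $v_m$ of the volumes of
geodesic $m$-simplices. This is an alternating cocycle of norm one.

By Lubotzky \cite{Lub}, some closed hyperbolic $m$-manifold has a fundamental
group that maps onto a non-abelian free group. Passing to a finite cover, we
obtain a torsion-free cocompact lattice $\La<\mathrm{Isom}^+(\HH^m)$ and an
epimorphism $\pi:\La\to\FF_7$. We fix them once and for all, independently of
$\Ga$. With $F$ and $\rho_0$ as in Lemma~\ref{lem:expansion}, we put
\[
\La_0=\pi^{-1}(F),\qquad \rho=\rho_0\circ\pi:\La_0\longrightarrow\Ga .
\]

\begin{lemma}\label{lem:primitive}
There are a constant $C\geq1$, depending only on $m$, and alternating functions
$\omega^y:(\HH^m)^m\to\RR$, indexed by $y\in\Ga$, such that
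\[
\delta\omega^y=\vol,\qquad\|\omega^y\|_\infty\leq C,\qquad
\omega^{\rho(\gamma)y}(\gamma x_1,\dots,\gamma x_m)=\omega^y(x_1,\dots,x_m)
\]
for all $y\in\Ga$ and $\gamma\in\La_0$.
\end{lemma}
\begin{proof}
Fix a finite generating set $S$ of $\La$ that contains lifts of $a_1,\dots,a_7$.
Let $N=\ker\rho$, so that $N\backslash\La=\Omega$. For finitely supported $\xi$ on
$\Omega$ put $\nabla\xi(p,s)=\xi(p)-\xi(ps)$. By Lemma~\ref{lem:expansion}, the
functional $\nabla\xi\mapsto\sum_p\xi(p)$ is well defined and has norm at most
$1/h$ on a subspace of $\ell^1(\Omega\times S)$. Extend it to
$f\in\ell^\infty(\Omega\times S)$ with $\|f\|_\infty\leq1/h$. Taking for $\xi$ a
Dirac function, we get
\[
\sum_{s\in S}\bigl(f(p,s)-f(ps^{-1},s)\bigr)=1\qquad\text{for all }p\in\Omega .
\]
Choose a compactly supported $m$-form $\alpha$ on $\HH^m$ whose $\La$-translates
add up to $1/v_m$ times the volume form. For $s\in S$ the form $\alpha-s_*\alpha$
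has integral zero, so it equals $d\beta_s$ for a compactly supported form
$\beta_s$. These choices do not involve $\Ga$. The form
\[
\beta=\sum_{\gamma\in\La}\sum_{s\in S}f(N\gamma,s)\,\gamma_*\beta_s
\]
is $N$-invariant and bounded by a constant depending only on $m$. Moreover
$d\beta=\sum_\gamma\gamma_*\alpha$.

Let $\omega(x_1,\dots,x_m)$ be the integral of $\beta$ over the oriented geodesic
simplex with these vertices. Stokes' theorem gives $\delta\omega=\vol$. Since
$m-1\geq2$, these simplices have volume at most $v_{m-1}$, so $\omega$ is bounded
by a constant depending only on $m$. Finally, choose a representative $y_0$ in
each right coset of $\rho(\La_0)$ in $\Ga$ and set
$\omega^{\rho(\gamma)y_0}=\gamma_*\omega$. This is well defined because $\omega$
is $N$-invariant.
\end{proof}

\subsection{Generic labels}
We need a version of the classical principle that a group with many involutions
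is close to abelian. Let $I=\{g\in\Ga\,|\,g^2=1\}$.

\begin{lemma}\label{lem:cover}
The group $\Ga$ is not covered by finitely many left translates of $I$ and of $H$.
\end{lemma}
\begin{proof}
Let $p$ be a minimal idempotent ultrafilter on $\Ga$. For $A\in p$ the set
$A'=\{g\,|\,g^{-1}A\in p\}$ belongs to $p$, and finitely many of its translates
cover $\Ga$ \cite[Theorems 4.12 and 4.39]{HS}. If $A\in p$ is a subgroup, then
$A'=A$. Hence every subgroup that belongs to $p$ has finite index.

Suppose there is a cover as in the statement. Then $cB\in p$ for some $c\in\Ga$,
where $B=H$ or $B=I$. Choosing $cx\in cB\cap(cB)'$, we find $x\in B$ with
$x^{-1}B\in p$. If $B=H$, this says that $H\in p$, which is impossible. So
$x\in I$ and $A=xI\in p$. Conjugation by $x$ inverts every element of $A$.

Let $a\in A\cap A'$. For $b\in A\cap a^{-1}A$, conjugation by $x$ inverts $a$, $b$
and $ab$, so $ab=ba$. The centralizer of $a$ therefore belongs to $p$ and has
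finite index. It follows that the subgroup of elements with finite conjugacy
class belongs to $p$, so it has finite index too. This subgroup is an FC-group,
hence amenable. Then $\Ga$ is amenable, a contradiction.
\end{proof}

Let $X\subset\HH^m$ be a finite union of $\La$-orbits and let $L>0$. As $\La$ is
residually finite, there is a finite index subgroup $\La_1<\La_0$ in which no
non-trivial element moves a point of $X$ by $2L$ or less. A map $\theta:X\to\Ga$
is \emph{equivariant} if $\theta(\gamma x)=\rho(\gamma)\theta(x)$ for all
$\gamma\in\La_1$. An ordered pair $(x,x')$ of distinct points of $X$ at distance
at most $L$ is a \emph{short pair}, and its \emph{label} is
$\theta(x)^{-1}\theta(x')$. The label depends only on the $\La_1$-orbit of the
pair.

\begin{lemma}\label{lem:labels}
There is an equivariant map $\theta:X\to\Ga$ such that no short pair has its label
in $H$, and short pairs in different $\La_1$-orbits have different labels.
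\end{lemma}
\begin{proof}
Let $x_1,\dots,x_k$ represent the $\La_1$-orbits in $X$. The values
$t_i=\theta(x_i)$ can be prescribed freely. By the choice of $\La_1$, every short
pair is equivalent to a pair $(x_i,\gamma_{ij}x_j)$ with $i\neq j$, and there is
at most one such $\gamma_{ij}\in\La_1$ for given $(i,j)$. The label of this pair
is
\[
\ell_{ij}=t_i^{-1}\rho(\gamma_{ij})t_j ,
\]
and $\ell_{ji}=\ell_{ij}^{-1}$.

Since $1\in I$, Lemma~\ref{lem:cover} shows that finitely many left translates of
$I\cup H$ always have infinite complement. We can thus choose successively finite
sets $T_1,\dots,T_k\subset\Ga$, each with more than $k^4$ elements, such that
$\ell_{ij}\notin I\cup H$ whenever $t_i\in T_i$ and $t_j\in T_j$. In particular
$\ell_{ij}\neq\ell_{ji}$.

Now pick the $t_i\in T_i$ uniformly and independently. If
$\{i,j\}\neq\{i',j'\}$, some variable occurs exactly once in the equation
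$\ell_{ij}=\ell_{i'j'}$, so this equation has probability less than $k^{-4}$.
There are at most $k^4$ such equations. Hence some choice satisfies none of them.
\end{proof}

Fix such a map $\theta$. A \emph{chart} of a finite set $A\subset\Ga$ with
$|A|\geq2$ is a pair $(g,x)$, where $g\in\Ga$ and $x:A\to X$, such that $x(A)$ has
diameter at most $L$ and
\[
a=g\,\theta(x(a))\qquad\text{for all }a\in A .
\]
The group $\La_1$ acts on the charts of $A$ by
$\gamma(g,x)=(g\rho(\gamma)^{-1},\gamma x)$. For $R\leq L$ we call $A$
\emph{$R$-small} if it has a chart whose image has diameter at most $R$.

\begin{lemma}\label{lem:charts}
\begin{enumerate}
\item Any two charts of $A$ lie in the same $\La_1$-orbit.
\item If $2R\leq L$ and two $R$-small sets have at least two common elements,
then their union is $2R$-small.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(g,x)$ and $(g',x')$ be charts of $A$, and fix $a\in A$. For each
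$a'\in A\setminus\{a\}$ the short pairs $(x(a),x(a'))$ and $(x'(a),x'(a'))$ both
have label $a^{-1}a'$. So some $\gamma\in\La_1$ maps the first to the second. It
does not depend on $a'$, because $\La_1$ acts freely. Thus $x'=\gamma x$, which
forces $g'=g\rho(\gamma)^{-1}$. This proves (i).

For (ii), use (i) to move one chart so that the two charts agree on the
intersection. Together they then form a chart of the union.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Lemma~\ref{lem:amenable} gives (i)$\Rightarrow$(ii), and the implications
(ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are immediate. We assume that $\Ga$ is not
amenable and show that (iv) fails. We use the notation of Section~\ref{sec:tools}
with $m=n-1$, and we set
\[
\lambda=\frac1{(m+1)(m+2)C},\qquad \varepsilon_n=\frac\lambda2 .
\]
These numbers depend only on $n$. Choose $0<\eta<1$ such that
\begin{equation}\label{eq:eta}
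(1+\lambda)(1-\eta)>(1+\varepsilon_n)(1+\eta).
\end{equation}

By the theorem of Gromov and Thurston \cite{Gromov}, the simplicial volume of
$\La\backslash\HH^m$ equals its volume divided by $v_m$. Lift the vertices of an
almost optimal fundamental cycle and normalize. This gives a finite real cycle
$z$, made of $(m+1)$-tuples of points of $\HH^m$ modulo $\La$, with
\begin{equation}\label{eq:efficient}
|z|_1\leq1,\qquad\vol(z)\geq1-\eta .
\end{equation}
Let $X$ be the $\La$-orbit of the vertices of $z$, and let $R_0>0$ bound the
diameters of its simplices. Choose an integer $J\geq 2^{m+3}(m+2)/\eta$ and put
\[
R_j=2^jR_0,\qquad L=R_{J+1}.
\]
For this $X$ and $L$, take $\La_1$ and $\theta$ as in Lemma~\ref{lem:labels}. We
replace $z$ by its transfer to $\La_1$, divided by the index $[\La:\La_1]$. It
still satisfies \eqref{eq:efficient}.

\subsection{The cochain}
Let $R\leq L/2$. If $g_1,\dots,g_m\in\Ga$ are distinct and form an $R$-small set
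with chart $(g,x)$, and $y\in\Ga$ is arbitrary, we put
\[
B_R(y;g_1,\dots,g_m)=\omega^{g^{-1}y}\bigl(x(g_1),\dots,x(g_m)\bigr).
\]
In all other cases we put $B_R=0$. The value does not depend on the chart, by
Lemma~\ref{lem:charts}(i) and the equivariance in Lemma~\ref{lem:primitive}.

We now define $b_R$ on $\Ga^{m+1}$. It vanishes on tuples with a repeated entry.
If $g_0,\dots,g_m$ are distinct and form an $R$-small set with chart $(g,x)$, then
\[
b_R(g_0,\dots,g_m)=(1+\lambda)\,\vol\bigl(x(g_0),\dots,x(g_m)\bigr).
\]
If they are distinct and do not form an $R$-small set, then
\[
b_R(g_0,\dots,g_m)=\lambda\sum_{i=0}^m(-1)^i
B_R(g_i;g_0,\dots,\widehat{g_i},\dots,g_m).
\]
The function $b_R$ is $\Ga$-invariant and alternating, and $\|b_R\|_\infty\leq2$.
No subset of $H$ has a chart, since labels lie outside $H$. Therefore
$b_R\in\cb^m(\Ga,H)$. Our cochain is the average
\[
b=\frac1J\sum_{j=1}^Jb_{R_j}\in\cb^m(\Ga,H).
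\]

\begin{lemma}\label{lem:estimate}
We have $\|\delta b\|_\infty\leq1+\eta$.
\end{lemma}
\begin{proof}
As $\delta b$ is alternating, it suffices to evaluate it on an ordering of a set
$A\subset\Ga$ with $m+2$ elements. Call $j\in\{1,\dots,J\}$ \emph{good} if every
$2R_j$-small subset of $A$ is $R_j$-small. A subset of $A$ that has a chart has a
well-defined diameter in $X$, and this diameter lies in at most one of the
intervals $(R_j,2R_j]$. So at most $2^{m+2}$ indices fail to be good. Their total
contribution to $|\delta b(A)|$ is at most $2^{m+2}\cdot2(m+2)/J\leq\eta$.

It remains to show that $|\delta b_R(A)|\leq1$ if $R=R_j$ with $j$ good. In this
case Lemma~\ref{lem:charts}(ii) shows that two $R$-small subsets of $A$ with at
least two common elements have an $R$-small union. There are three cases.

\emph{Case 1: $A$ is $R$-small.} All faces can be evaluated in one chart, and
$\delta b_R(A)=0$ because $\vol$ is a cocycle.

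\emph{Case 2: $A$ is not $R$-small, but it has an $R$-small subset
$\{g_0,\dots,g_m\}$ with $m+1$ elements.} Let $(g,x)$ be a chart of this subset,
write $x_i=x(g_i)$, and let $y$ be the remaining element of $A$. A subset of $A$
that contains $y$ and has at least $m$ elements contains at least $m-1\geq2$ of
the $g_i$. It cannot be $R$-small, for otherwise $A$ would be. Consequently
\[
b_R(y,g_0,\dots,\widehat{g_i},\dots,g_m)
=\lambda\,\omega^{g^{-1}y}(x_0,\dots,\widehat{x_i},\dots,x_m)
\]
for every $i$, and
\begin{align*}
\delta b_R(y,g_0,\dots,g_m)
&=(1+\lambda)\vol(x_0,\dots,x_m)-\lambda\,\delta\omega^{g^{-1}y}(x_0,\dots,x_m)\\
&=\vol(x_0,\dots,x_m).
\end{align*}
This has absolute value at most $1$.

\emph{Case 3: no subset of $A$ with $m+1$ elements is $R$-small.} Then
$|b_R|\leq\lambda(m+1)C$ on each of the $m+2$ faces, so $|\delta b_R(A)|\leq1$ by
the choice of $\lambda$.
\end{proof}

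\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $\theta$ sends $z$ to a cycle $\theta_*z\in\ch_m(\Ga)$ of norm at most
$1$. The action of $\La_1$ on $X$ is free, so the tuples of points of $X$ modulo
$\La_1$ compute the homology of $\La_1$, and $\theta$ induces $\rho_*$ in
homology. Since $\rho$ factors through a free group and $m\geq2$, the cycle
$\theta_*z$ is a boundary.

A simplex of $z$ with distinct vertices is sent to an $R_0$-small set of $m+1$
distinct elements. A simplex with a repeated vertex contributes neither to
$b(\theta_*z)$ nor to $\vol(z)$. Thus
\[
b(\theta_*z)=(1+\lambda)\vol(z)\geq(1+\lambda)(1-\eta).
\]
Let $b'$ be any cochain with $\delta b'=\delta b$. The cocycle $b'-b$ vanishes on
the boundary $\theta_*z$. Using \eqref{eq:eta} and Lemma~\ref{lem:estimate}, we
obtain
\[
\|b'\|_\infty\geq b'(\theta_*z)=b(\theta_*z)
>(1+\varepsilon_n)(1+\eta)\geq(1+\varepsilon_n)\|\delta b\|_\infty .
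\]
So (iv) fails for $b$.
\end{proof}

\section{Proof of Theorem~\ref{thm:monster}}\label{sec:monster}

We first prove Proposition~\ref{prop:fill}. Fix $n\geq1$, a non-trivial
torsion-free hyperbolic group $\Ga$ and an integral $n$-cycle $z\neq0$. The letter
$K$ denotes constants that depend only on $n$.

\subsection{A coloured cycle}
Let $E$ be the contractible $\Delta$-complex whose $k$-simplices are the elements
of $\Ga^{k+1}$, and let $B=\Ga\backslash E$. The cellular chain complex of $B$ is
the bar complex, so we may regard $z$ as a singular cycle in $B$.

Let $Y\subset B$ be the third barycentric subdivision of the finite subcomplex
spanned by the simplices of $z$. The second subdivision of a $\Delta$-complex is
simplicial. Hence $Y$ is a flag complex of pure dimension $n$, and its vertices
have colours $0,\dots,n$ such that each $n$-simplex has one vertex of each colour.
Applying the subdivision operator three times to $z$, we get a cycle
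\[
y=\sum_\sigma y_\sigma\,\sigma,\qquad |y|_1\leq K|z|_1 ,
\]
where $\sigma$ runs over the $n$-simplices of $Y$, with their vertices ordered by
colour. The standard chain homotopy \cite[Section 2.1]{Hatcher} shows that $z-y$
bounds an integral singular chain in $B$ of norm at most $K|z|_1$. Because $y$ is
a cycle,
\begin{equation}\label{eq:cycle}
\sum_{\sigma\supset\tau}y_\sigma=0\qquad\text{for every $(n-1)$-simplex $\tau$ of }Y.
\end{equation}

\subsection{Hyperbolization}
We use the hyperbolized cube of Charney and Davis \cite[Corollary 6.2]{CD}. This
is a compact connected oriented hyperbolic $(n+1)$-manifold with corners $Q$,
with totally geodesic facets $Q_i^0,Q_i^1$ for $0\leq i\leq n$. The facets may be
disconnected. They meet orthogonally, with the same intersection pattern as the
facets of the cube $[0,1]^{n+1}$, and each $0$-dimensional face is a single point.

Let $o$ be the point $\bigcap_iQ_i^0$. Fix a triangulation of $Q$ by geodesic
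simplices in which every face is a full subcomplex, order its vertices, and let
$[Q]$ be the fundamental chain. All of this depends only on $n$. For $q\in Q$ and
$e\in\{0,1\}$ put $I^e(q)=\{i\,|\,q\in Q_i^e\}$.

Take one copy $Q_{s,\sigma}$ of $Q$ for each $s\in(\ZZ/2)^{n+1}$ and each
$n$-simplex $\sigma$ of $Y$. Identify the copies of a point $q$ in $Q_{s,\sigma}$
and $Q_{s',\sigma'}$ when
\begin{itemize}
\item $s_i=s_i'$ for all $i\notin I^1(q)$, and
\item $\sigma$ and $\sigma'$ have the same vertex of colour $i$ for all
$i\notin I^0(q)$.
\end{itemize}
The result is a finite connected piecewise hyperbolic simplicial complex $Z$.

Consider a point $q\in Q_{s,\sigma}$, and let $\tau$ be the face of $\sigma$
spanned by the colours outside $I^0(q)$. The link of $q$ in $Z$ is the spherical
join of a round sphere with the link of $\tau$ in $Y$, where the latter carries
the all-right metric and either factor may be empty. Links in a flag complex are
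flag. By Gromov's criterion \cite[Theorem II.5.18]{BH}, all links in $Z$ are
$\CAT(1)$.

The copies of $o$ in the pieces $Q_{0,\sigma}$ form a single vertex $v$, whose
link is $Y$. Let $W\subset Z$ be the complement of the open star of $v$. We
identify the boundary of this star with $Y$ by radial projection.

\begin{lemma}\label{lem:bounds}
The cycle $y$ bounds an integral singular chain in $W$ of norm at most $K|y|_1$.
\end{lemma}
\begin{proof}
Consider the chain
\[
\zeta=\sum_{s,\sigma}(-1)^{s_0+\dots+s_n}\,y_\sigma\,[Q_{s,\sigma}].
\]
Its boundary terms on the facets $Q_i^1$ cancel in pairs, by changing $s_i$. Those
on the facets $Q_i^0$ cancel by \eqref{eq:cycle}. So $\zeta$ is a cycle, and
$|\zeta|_1\leq K|y|_1$.

Deleting the simplices that contain $v$ leaves a chain in $W$. Up to sign, its
boundary is the cycle $y'$ obtained from $y$ by subdividing every simplex
according to the link of $o$ in $Q$. This is one fixed subdivision of the standard
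$n$-simplex. By induction on the faces of the standard simplex, choose a chain
homotopy between the simplex and this subdivision that is carried by the faces.
Using it in every $\sigma$, we see that $y-y'$ bounds an integral chain in $Y$ of
norm at most $K|y|_1$.
\end{proof}

Let $B'=B\cup_YW$ and $\Ga'=\pi_1(B')$.

\begin{lemma}\label{lem:hyperbolic}
The group $\Ga'$ is torsion-free and hyperbolic, and the map $\Ga\to\Ga'$ is an
embedding with malnormal image.
\end{lemma}
\begin{proof}
Let $\widehat Y$ be the preimage of $Y$ in $E$. It is a locally finite flag
complex, possibly disconnected, on which $\Ga$ acts freely with quotient $Y$. View
the star of $v$ as the quotient by $\Ga$ of the cone on $\widehat Y$. This turns
$Z$ into a complex of groups with local group $\Ga$ at $v$ and trivial local
groups elsewhere. Its fundamental group is $\Ga'$, by van Kampen's theorem.

The links in all local developments are $\CAT(1)$. By
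\cite[Theorem III.$\mathcal C$.4.17]{BH}, the complex of groups is developable and
its simply connected development $\widehat Z$ is $\CAT(-1)$. So $\Ga$ embeds in
$\Ga'$, and $\Ga'$ acts on $\widehat Z$ with quotient $Z$. The vertices above $v$
have the conjugates of $\Ga$ as stabilizers, and all other points have trivial
stabilizer. An element of finite order fixes a point, so $\Ga'$ is torsion-free.
An element that fixes two vertices fixes the geodesic between them, so $\Ga$ is
malnormal.

The $1$-skeleton of $\widehat Z$ is quasi-isometric to $\widehat Z$, hence
hyperbolic. It has finitely many orbits of edges and trivial edge stabilizers. We
claim that it is fine, that is, each edge lies in only finitely many circuits of
any given length $k$. It suffices to show that, in such a circuit, each edge
leaves only finitely many possibilities for the next one. This is clear at a
vertex of finite valence.

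Let $u$ be a vertex of the circuit lying above $v$. The two neighbours of $u$ on
the circuit are joined by a path of at most $k$ edges that avoids $u$. This path
stays outside a small ball about $u$ of fixed radius. The nearest point projection
to that ball does not increase lengths. So the two edges at $u$ define directions
whose distance in the link $\widehat Y$ is bounded in terms of $k$. As
$\widehat Y$ is locally finite with finitely many shapes of simplices, the claim
follows.

By Bowditch's definition \cite{Bowditch}, $\Ga'$ is hyperbolic relative to $\Ga$.
Since $\Ga$ is hyperbolic, so is $\Ga'$ \cite[Corollary 2.41]{Osin}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fill}]
By the construction of $y$ and Lemma~\ref{lem:bounds}, the cycle $z$ bounds an
integral singular chain in $B'$ of norm at most $K|z|_1$. Join every point of $B'$
to the unique vertex of $B$ by a path, using the constant path for that vertex.
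The edges of a singular simplex then define elements of $\Ga'$. This gives a chain
map from the singular complex of $B'$ to $\ch_*(\Ga')$. It does not increase
norms, and on the cells of $B$ it is the inclusion
$\ch_*(\Ga)\subset\ch_*(\Ga')$. Together with Lemma~\ref{lem:hyperbolic}, this
proves the proposition.
\end{proof}

\subsection{The limit group}
We need the following case of a theorem of Ol'shanskii \cite[Theorem 2]{Olsh}; see
also \cite[Theorem 1]{Min}.

\begin{thm}[Ol'shanskii]\label{thm:olsh}
Let $G$ be a torsion-free hyperbolic group, let $H_1,\dots,H_k$ be non-cyclic
subgroups, $k\geq1$, and let $M\subset G$ be finite. There is an epimorphism
$\varphi$ from $G$ onto a non-cyclic torsion-free hyperbolic group $\bar G$ such
that $\varphi(H_i)=\bar G$ for all $i$, the map $\varphi$ is injective on $M$, and
the centralizer of $\varphi(a)$ is the image of the centralizer of $a$ for every
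$a\in M$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:monster}]
Let $\Ga_0=\Ga$. We fix the following sequences, indexed by $i\geq0$:
\begin{itemize}
\item finite sets $M_0\subset M_1\subset\cdots$ with union $\Ga_0$, where $M_0$
contains $M$ as well as $ab$ and $ba$ for some non-commuting pair $a,b$;
\item a list $(L_i)$ of all non-cyclic torsion-free hyperbolic groups;
\item a list $(a_i,b_i)$ of all pairs of elements of $\Ga_0$;
\item a list $(z_i)$ of the integral chains of $\Ga_0$ of positive degree, in which
each chain occurs infinitely often.
\end{itemize}

Suppose that a non-cyclic torsion-free hyperbolic quotient $\Ga_i$ of $\Ga_0$ has
been constructed. If the image of $z_i$ in $\ch_*(\Ga_i)$ is a cycle, let $\Ga_i'$
be the group that Proposition~\ref{prop:fill} provides for it. Otherwise let
$\Ga_i'=\Ga_i$. Apply Theorem~\ref{thm:olsh} to $G=\Ga_i'\ast L_i$ and to the image
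of $M_i$. As subgroups take $\Ga_i$ and $L_i$, and also the subgroup generated by
the images of $a_i$ and $b_i$ if these do not commute. Call the quotient
$\Ga_{i+1}$. The map $\Ga_i\to\Ga_{i+1}$ is onto, and we let $T$ be the direct
limit of these maps.

The group $T$ is torsion-free, and the map $\Ga_0\to T$ is injective on $M_0$. In
particular $T$ is non-abelian and infinite. It is a quotient of every $L_i$. Among
these are $\FF_2$ and the torsion-free cocompact lattices in $\mathrm{Sp}(2,1)$,
which have property (T). This proves (iii).

Let $a\in M_i$ have non-trivial image in $T$. For $j\geq i$ the subgroup $\Ga_j$ is
malnormal in $\Ga_j'\ast L_j$. So the centralizer of $a$ in $\Ga_{j+1}$ is the image
of its centralizer in $\Ga_j$. Hence its centralizer in $T$ is the image of its
centralizer in $\Ga_i$, which is cyclic. On the other hand, any two non-commuting
elements of $T$ generate $T$ by construction. A proper subgroup is therefore
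abelian, and hence cyclic. This proves (ii).

If $T$ had a non-trivial proper normal subgroup, that subgroup would be infinite
cyclic, and its centralizer would be cyclic of index at most two. Being
torsion-free, $T$ would be cyclic. So $T$ is simple.

Finally, let $z$ be an integral $n$-cycle of $T$ with $n\geq1$. Lift it to a chain
$\tilde z$ of $\Ga_0$ with the same norm. The finite chain $\partial\tilde z$
vanishes in $T$, so it vanishes in $\Ga_i$ for all large $i$. Choose such an $i$
with $z_i=\tilde z$. In $\Ga_i'$ the image of $\tilde z$ bounds an integral chain
of norm at most $K_n|z|_1$. Pushing this chain forward along
$\Ga_i'\to\Ga_{i+1}\to T$ gives a filling of $z$ with the same bound. Thus
$\mathrm H_n(T;\ZZ)=0$, and $T$ is boundedly acyclic by Lemma~\ref{lem:ubc}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:relative}]
A subgroup $H<T$ is cyclic or equal to $T$, so it is boundedly acyclic. For
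$n\geq2$ the claim follows from \eqref{eq:les}, and for $n=1$ it holds for every
pair of groups.
\end{proof}

\end{document}
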